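\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\YY}{\mathcal Y}
\newcommand{\Fix}{\operatorname{\mathsf{Fix}}}
\newcommand{\Lef}{\operatorname{\mathsf{Lef}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\colon\thinspace}
\newcommand{\step}[1]{\medskip\noindent{\em #1.}\ }

\begin{document}

\title{\bf Finite orbits of analytic actions of solvable groups with real eigenvalues}
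\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every analytic action of a real supersoluble Lie group on a compact manifold with nonzero Euler characteristic has a finite orbit. The manifold may have any dimension, and the group may have infinitely many components. The theorem covers closed groups of real triangular matrices, such as lattices in Sol, as well as solvable Baumslag--Solitar groups and all nilpotent groups. Up to finite index, the hypothesis is also necessary among polycyclic groups, and more generally among compactly generated Lie groups with nilpotent commutator subgroup.
\end{abstract}

\section*{Introduction}

Let $M$ be a compact real analytic manifold of any dimension, possibly with boundary, and let $\chi(M)$ be its Euler characteristic. Lie groups are not assumed connected, so discrete groups are included. An action of $G$ on $M$ is {\em analytic} if the map $G\times M\to M$ is analytic. We write $\Fix G$ for the set of fixed points.

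A connected Lie group is {\em supersoluble} if its Lie algebra has a chain of ideals with one-dimensional quotients. Hirsch and Weinstein \cite{HW} proved that an analytic action of such a group has a fixed point when $M$ is a surface and $\chi(M)\ne0$. Abelian and nilpotent groups had been treated, for continuous actions, by Lima \cite{Li} and Plante \cite{Pl}. Later Turiel \cite{Tu} listed the Lie algebras acting analytically without fixed point on these surfaces, and Hirsch and Turiel \cite{HT} obtained local versions. In higher dimensions there are the theorems of Bonatti \cite{Bo}, for two commuting analytic vector fields in dimension at most $4$, and of Hirsch \cite{Hi17}, for abelian Lie algebras in dimension $3$. The case of nilpotent groups in dimensions above $2$ is raised as a question in \cite{Hi14}.

For disconnected groups one must ask for a finite orbit, since finite groups can act on $S^2$ without fixed point. Ghys \cite{Gh} found such an orbit for nilpotent groups of analytic diffeomorphisms of $S^2$, and Rib\'on \cite{Ri} extended this to $C^1$ actions. Guelman and Liousse \cite{GL} studied Baumslag--Solitar groups on surfaces.

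Here we remove from the theorem of \cite{HW} both the restriction on the dimension and the assumption of connectedness. Call $G$ {\em real supersoluble} if it has closed normal subgroups
\[1=G_0\subset G_1\subset\dots\subset G_l=G\]
such that each factor $G_i/G_{i-1}$ is a torus, a line, or a discrete abelian group $A$ with the following property: $A\otimes\QQ$ is a union of finite-dimensional $G$-invariant subspaces on which every element of $G$ has only real eigenvalues. Subgroups of finite index inherit this condition.

\begin{theorem}\label{main}
Let $G$ be a real supersoluble Lie group and $M$ a compact analytic manifold with $\chi(M)\ne0$. Then every analytic action of $G$ on $M$ has a finite orbit.
\end{theorem}

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{main} holds when $G$ is
\begin{description}
\item[(i)] a closed group of real upper triangular matrices;
\item[(ii)] any group of upper triangular matrices over a totally real number field, with the discrete topology;
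\item[(iii)] nilpotent, with no assumption of finite generation;
\item[(iv)] connected and supersoluble, in which case the orbit is a fixed point.
\end{description}
\end{corollary}
\begin{proof}
A central factor can always be refined into factors of the required kinds. This gives (iii). For (ii), filter the unipotent elements by superdiagonals. The eigenvalues that occur are conjugates of elements of the field. For (iv), divide by the closure of a normal one-parameter subgroup, which is a line or a torus, and use induction.

In (i), let $N$ be the group of unipotent elements of $G$, so that $G/N$ is abelian. Its identity component $N^\circ$ has a $G$-invariant series whose factors are lines. If $U$ is the Zariski closure of $N$, then $N/N^\circ$ is a lattice in $U/N^\circ$, and it meets the terms of the upper central series in lattices \cite[Chapter II]{Ra}. The eigenvalues of $G$ on the resulting factors occur in its action on triangular matrices by conjugation, so they are real.
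\end{proof}

Example 3 of \cite{HW} is a fixed point free action obtained from the Euclidean motions of the plane. For a large class of groups, actions of this sort are the only obstruction:

\begin{theorem}\label{sharp}
Let $G$ be a compactly generated Lie group with nilpotent commutator subgroup. The following are equivalent:
\begin{description}
\item[(a)] every analytic action of $G$ on a compact manifold with nonzero Euler characteristic has a finite orbit;
\item[(b)] every projective action of $G$ on $\RR P^2$ has a finite orbit;
\item[(c)] $G$ has a real supersoluble subgroup of finite index.
\end{description}
\end{theorem}

An action without finite orbit of a subgroup of index $m$ on $\RR P^2$ induces one of the whole group on $(\RR P^2)^m$. Hence (a) and (c) remain equivalent for finite extensions of these groups. By Mal'cev's theorems this includes all polycyclic groups and all finitely generated solvable linear groups. We do not settle which of the other finitely generated solvable groups satisfy (a).

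Analyticity is needed in Theorem \ref{main}, by Lima's action of the affine group on $S^2$ \cite{Li}. The next example shows that the word ``closed'' is needed in Corollary \ref{cor}(i).

\begin{example}
For $\lambda>1$ let $G_\lambda$ be the abstract group generated by $x\mapsto x+1$ and $x\mapsto\lambda x$. If some positive power of $\lambda$ is a totally real algebraic number, then $G_\lambda$ satisfies (c), and hence (a). Otherwise there is a ring homomorphism $\ZZ[\lambda,\lambda^{-1}]\to\CC$ taking $\lambda$ to a number $\lambda'$ with no real positive power. The maps $z\mapsto z+1$ and $z\mapsto\lambda'z$ of $\CC\subset\RR P^2$ then define an action of $G_\lambda$ without finite orbit.
\end{example}

The proof of Theorem \ref{main} sorts the fixed points of an abelian normal subgroup according to their jets, as in Gromov's theory of geometric structures \cite{Gr}. We show that one of the resulting sets has a component with nonzero Euler characteristic. Reality of the eigenvalues then allows us to replace this set by a $G$-invariant one. The first step uses Kashiwara's index theorem, together with a dimension count familiar from equivariant homotopy theory (compare tom Dieck \cite{tD}).

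\section*{Proof of Theorem \ref{main}}

The double of $M$ has a natural analytic structure, in which $\pm\sqrt{x}$ replaces a coordinate $x$ defining the boundary. Actions lift to it, and its Euler characteristic is $2\chi(M)-\chi(\partial M)$. Passing to the double or to $\partial M$, we may work with closed manifolds. These are taken to be analytically embedded in Euclidean space. Put $n=\dim M$.

{\em Definable} means definable in the o-minimal structure $\RR_{\rm an}$, that is, globally subanalytic. We use the standard theory \cite{vdD,DM}: definable choice (also of representatives for equivalence relations), generic triviality, Whitney stratifications, and the fact that a positive definable function of $\eps>0$ exceeds a power of $\eps$ near $0$. A definable group of matrices is semialgebraic \cite{PPS}. It is therefore closed, has finitely many components, and has finite index in its real Zariski closure. In particular, definable subgroups of $\RR^k$ and of $\RR_{>0}^k$ are cells.

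Let $\chi_c$ be the additive Euler characteristic of definable sets. We call a definable set {\em essential} if one of its components has $\chi_c\ne0$. By generic triviality, every definable map on an essential set has an essential fibre.

An {\em $r$-frame} at $p$ is the $r$-jet at $0$ of a chart $(\RR^n,0)\to(M,p)$. The $r$-frames form a principal bundle $P^r$ under the linear algebraic group $J^r$ of $r$-jets of diffeomorphisms of $(\RR^n,0)$. Let $B$ be a finitely generated abelian group acting analytically on $M$, or an analytic flow. Then $\Hom(B,J^r)$ is a real affine variety; for a flow it is the Lie algebra of $J^r$. A frame $c$ at a point of $\Fix B$ gives the homomorphism $b\mapsto c^{-1}bc$. The {\em $r$-class} $C_\rho$ is the set of fixed points at which some frame gives $\rho$. The $r$-classes partition $\Fix B$ into the fibres of a definable map.

Let $\OO$ be the ring of analytic functions on $M$, which is Noetherian \cite{Fr}, and let $V(I)\subset M$ be the zero set of an ideal $I$. A closed subvariety $Y\subset\Hom(B,J^r)$ invariant under conjugation defines an ideal $I_Y$. In local coordinates it is generated by the equations $b(z)=z$ for the generators $b$ of $B$, and by the equations of $Y$ evaluated on their Taylor coefficients at $z$ of orders $1,\dots,r$. (For a flow, use the vector field.) Modulo the first set of equations, a change of coordinates conjugates these jets. So $I_Y$ does not depend on the coordinates. A real orbit of an algebraic group is open and closed in the set of real points of the complex orbit. Consequently $C_\rho$ is open and closed in $V(I_Y)\setminus V(I_{Y'})$, where $Y$ is the closure of the complex orbit of $\rho$ and $Y'$ is the complement of that orbit in $Y$.

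To recognize unions of classes we use a larger field. Let $\RR^*$ be a nonprincipal ultrapower of $\RR$ indexed by the positive integers, and let $\FF=\RR^*((t^{\QQ}))$ be the field of Hahn series. Restricted analytic functions extend to $\FF$ by Taylor expansion, and this makes $\FF$ an elementary extension of $\RR_{\rm an}$ \cite[\S2]{DMM}. The field $\FF$ is complete for the $t$-adic absolute value, which defines its order topology. So we may speak of $\FF$-analytic germs. Real analytic maps are $\FF$-analytic, and every formal power series over $\RR^*$ converges near $0$.

For finitely generated $B$, a {\em symmetry} is an invertible $\FF$-analytic germ
\[\phi\co(M(\FF),x)\to(M(\FF),y),\qquad x,y\in(\Fix B)(\FF),\]
commuting with $B$. It is then also a symmetry at the fixed points near $x$, and it preserves the ideals $I_Y$. A definable set $S\subset\Fix B$ is {\em natural} if all symmetries preserve $S(\FF)$. Naturality is retained under Boolean operations and closure, and on passing to loci defined by local differentiable conditions, such as Whitney's conditions. Indeed, these conditions are first order, and their invariance under coordinate changes follows from Taylor's formula and the inverse function theorem, which hold over $\FF$. This applies to the set of points where $S$ is an analytic $d$-manifold, because by Tamm's theorem \cite{Ta} it is the set where $S$ is a $C^q$ $d$-manifold, for some finite $q$.

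\begin{lemma}\label{jets}
A natural set is a union of $r$-classes for some $r$. Hence an essential natural set contains an essential class.
\end{lemma}
\begin{proof}
Otherwise there are, for each $r$, points $x_r\in S$ and $y_r\notin S$ in the same $r$-class. In the charts of a finite atlas, choose polynomial maps conjugating the $r$-jets of $B$ at these points. In the ultrapower we obtain points $x\in S(\RR^*)$ and $y\notin S(\RR^*)$, and an invertible formal series over $\RR^*$ conjugating the Taylor series of $B$ at $x$ and $y$. Over $\FF$ it is a symmetry, a contradiction.
\end{proof}

The following form of the Lefschetz theorem is proved in the next section.

\begin{proposition}\label{index}
Let $f$ be an analytic diffeomorphism of a closed connected manifold, with Lefschetz number $\Lef f\ne0$. Then $\Fix f$ contains an essential set that is natural for $\langle f\rangle$.
\end{proposition}

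To apply it repeatedly, we must pass from singular sets to manifolds and back.

\begin{lemma}\label{res}
Let $I,I'\subset\OO$ be ideals such that $V(I)\setminus V(I')$ is essential. Then there are an essential closed manifold $M_1$, with $\dim M_1\le\dim V(I)$, and an analytic map $\pi\co M_1\to V(I)\subset M$ with these properties:
\begin{description}
\item[(i)] analytic actions preserving $I$ and $I'$ lift to $M_1$, and an element fixing $V(I)$ pointwise lifts to the identity;
\item[(ii)] an invertible $\FF$-analytic germ at $x$ preserving $I$ and $I'$ lifts to an $\FF$-analytic isomorphism over a neighborhood of $x$.
\end{description}
These lifts are compatible with composition.
\end{lemma}
\begin{proof}
We use Temkin's theorem \cite[Theorem 1.1.11]{Te}. For a quasi-excellent Noetherian scheme $V$ over $\QQ$ with a closed subscheme $V'$, there is a sequence of blowups over $V'\cup V_{\rm sing}$, functorial for regular morphisms, after which $V$ is regular and the preimage of $V'$ is a divisor whose support has simple normal crossings.

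Both $\OO$ and the ring $\OO_x$ of $\FF$-analytic germs at $x$ are regular, satisfy the Jacobian criterion, and are excellent \cite[\S40]{Ma}. Let $\mathfrak p\subset\OO$ be the ideal of functions vanishing at $x$. By the Jacobian criterion, a regular system of parameters of $\OO_{\mathfrak p}$ has independent differentials at $x$. Thus $\OO_{\mathfrak p}\to\OO_x$ is flat with geometrically regular closed fibre. Since $\OO_{\mathfrak p}$ is excellent, Andr\'e's theorem \cite{An} says that this map is regular. Therefore reduction, passage to the singular locus, and Temkin's construction are all respected by the germs in (ii). The isomorphisms induced on blowups involve finitely many convergent series, so they are defined over neighborhoods. The same constructions are respected by the actions in (i), and analytic actions lift to blowups of invariant ideals.

Let $V$ and $V'\subset V$ be the reduced schemes defined by $I$ and $I+I'$. If the real points of $V_{\rm sing}\setminus V'$ form an essential set, replace $V$ by $V_{\rm sing}$ and repeat. By additivity we reach a stage at which $V\setminus(V'\cup V_{\rm sing})$ has an essential set of real points. Resolve the pair $(V,V'\cup V_{\rm sing})$ and take the real points of a suitable dimension. We obtain a closed manifold $N$ with a normal crossing hypersurface $D$ such that $N\setminus D$ is essential.

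Blow up in turn the strict transforms of the $j$-fold loci of $D$, for $j=n,\dots,2$. Then $D$ becomes a transverse union of smooth hypersurfaces $D_1,\dots,D_n$, canonically indexed by $j$. Put $N_J=\bigcap_{j\in J}D_j$, with $N_\varnothing=N$, and let $N_J^\circ$ be the complement in $N_J$ of the other $D_j$. Choose $J$ maximal with $N_J^\circ$ essential. For each $j\notin J$ in turn, cut $N_J$ along $D_j$ and double. The resulting closed manifold $M_1$ has charts given by substitutions $x_j=\pm t_j^2$, so real and $\FF$-analytic isomorphisms lift to it.

Each component of $M_1$ is a disjoint union of finite coverings of a single component of $N_J^\circ$ and of components of smaller strata. The latter have $\chi_c=0$. Hence $M_1$ is essential. Finally, an element fixing $V(I)$ pointwise fixes the dense set $N\setminus D$, and so acts trivially at every later stage.
\end{proof}

\begin{lemma}\label{thom}
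Let $\pi\co M_1\to M$ be an analytic map of closed manifolds, and let $S\subset M_1$ be definable. Then $\pi(S)$ is a finite disjoint union of definable manifolds, over each of which $S$ is locally trivial. Each of them is preserved by every invertible real or $\FF$-analytic germ on $M$ that lifts, over a neighborhood, to an isomorphism preserving $S$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the analytic locus of top dimension in $\pi(S)$. Give $\pi^{-1}(\Sigma)$ its canonical Whitney stratification compatible with $S$, obtained by successively removing singular points and points where Whitney's conditions fail. Delete from $\Sigma$ the closure of the set of critical values of $\pi$ on the strata. Thom's first isotopy lemma applies over what is left. The rest of $\pi(S)$ has smaller dimension, and we repeat the process there. No choices have been made, and all the loci are defined by local differentiable conditions.
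\end{proof}

We record two consequences of $\chi(M)\neq0$. First, every diffeomorphism $f$ has a positive power with $\Lef f^j\ne0$ (Fuller \cite{Fu}), since the sequence $\Lef f^j$ satisfies a linear recurrence that can be run backwards to $j=0$. Second, the sum of the Lefschetz numbers over a finite group is divisible by its order. Hence
\begin{equation}\label{finite}
\text{a finite group of order $>|\chi(M)|$ contains $f\ne1$ with $\Lef f\ne0$.}
\end{equation}

\begin{proposition}\label{abelian}
Let a discrete abelian group $A$ act analytically on an essential closed manifold $M$. Then there are a subgroup $A'$ of finite index and a finitely generated $B\subset A'$ such that $\Fix B=\Fix A'$ and $B$ has an essential class.
\end{proposition}

The conclusion persists when $B$ is enlarged inside $A'$, since this only subdivides the classes. The equality $\Fix B=\Fix A'$ holds for all large $B$ because $\OO$ is Noetherian.

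\begin{proof}
We use induction on $\dim M$. Passing to an essential component and its stabilizer, we may assume $M$ connected. If $A$ acts through a finite group, let $A'$ be the kernel. Otherwise the remarks above give $f\in A$ acting nontrivially with $\Lef f\ne0$. By Proposition \ref{index} and Lemma \ref{jets}, $\langle f\rangle$ has an essential class. Apply Lemma \ref{res} to its ideals $I_Y,I_{Y'}$. We obtain an $A$-equivariant map $\pi\co M_1\to M$ with $\dim M_1<\dim M$.

By induction we find $A'$, $B$ and an essential class $C\subset M_1$. Since $f$ acts trivially on $M_1$, we may adjoin it to $A'$ and $B$. We may also arrange that $\Fix B=\Fix A'$ in $M$. Every symmetry of $B$ on $M$ commutes with $f$, and so it lifts to $M_1$. The lift commutes with $B$ and therefore preserves $C$. By Lemma \ref{thom}, $\pi(C)$ is a finite disjoint union of natural sets over which $C$ is locally trivial. The Euler characteristic of a component of $C$ is an integral combination of those of their components. So one of them is essential, and Lemma \ref{jets} applies.
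\end{proof}

Now let $G$ act analytically on a closed connected manifold $M$. A {\em reduction} of $M$ is an essential closed manifold of smaller dimension, with an analytic action of a subgroup of finite index in $G$ and an equivariant map to $M$. Real eigenvalues enter through the next lemma.

\begin{lemma}\label{average}
Let $B$ be a finitely generated abelian group or a flow, acting nontrivially on $M$. Let $\YY\subset\Hom(B,J^r)$ be a closed subvariety invariant under conjugation, with an algebraic action of $(\RR^\times)^k$ commuting with conjugation. Suppose $\mu\co G\to\RR_{>0}^k$ is a homomorphism such that
\[gC_\rho=C_{\mu(g)\rho}\qquad(g\in G,\ \rho\in\YY).\]
If $C_\rho$ is essential for some $\rho\in\YY$, then $M$ has a reduction.
\end{lemma}
\begin{proof}
Let $T$ be the intersection of $\RR_{>0}^k$ with the Zariski closure of $\mu(G)$. It is the smallest definable group containing $\mu(G)$. A definable subset of $T$ has a definable stabilizer, so $T$ has no proper nonempty $G$-invariant definable subset. Apply Lemma \ref{thom} to the projection onto $T$ of the $G$-invariant set
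\[S=\{(x,\tau)\co \tau\in T,\ x\in C_{\tau\rho}\}\subset M\times(\RR P^1)^k.\]
It shows that $S$ is a bundle over the cell $T$ with fibre $C_\rho$. Hence $S$ is essential.

Let $W$ be the image of $S$ in $M$, and let $T'\subset T$ be the stabilizer of the conjugacy class of $\rho$. Then $S\to W$ is a pullback of the bundle $T\to T/T'$. The fibre $T'$ is a cell, so $W$ is essential. Moreover $W$ is open and closed in $V(I_Y)\setminus V(I_{Y'})$, where $Y$ and $Y'$ now come from the orbit of $\rho$ under the complexification of $J^r\times T$. Both zero sets are $G$-invariant and lie in $\Fix B\ne M$. Apply Lemma \ref{res} to the ideals of all functions vanishing on them.
\end{proof}

We also need a simple case of the rigidity of invariant sets of Anosov maps (compare Zeghib \cite{Ze}).

\begin{lemma}\label{torus}
Let $\gamma$ be an automorphism of $\RR^m/\ZZ^m$ that is diagonalizable with positive eigenvalues, all different from $1$. Then every nonempty invariant definable set contains a point of finite order.
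\end{lemma}
\begin{proof}
We replace $\gamma$ by powers as needed. Among the nonempty definable subsets invariant under a power of $\gamma$, choose $S$ of least dimension $d$. We may take $S$ to be a manifold; it has finite volume. If $\tau_x$ is a unit tangent $d$-vector at $x$, then $\int_S|\gamma^j\tau_x|=\operatorname{vol}S$ for all $j\in\ZZ$. So $\tau_x$ has no component in an eigenspace with eigenvalue other than $1$. Therefore $T_{\gamma x}S=\gamma T_xS=T_xS$.

Thus the fibres of the Gauss map are invariant, and by minimality they have dimension $d$. Replace $S$ by a component of the interior of one of them. Now $S$ is open in a coset $L$ of a connected Lie subgroup. It is relatively compact in the manifold topology of $L$, because its preimage in the unit cube has finitely many components. On the quotient of $L$ by the maximal compact subgroup, $\gamma$ induces a hyperbolic affine map preserving a nonempty bounded open set. So this quotient is a point and $L$ is a torus. Periodic points are then dense in $L$, and they have finite order.
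\end{proof}

We can now prove Theorem \ref{main}. Suppose it fails for $G$. Allowing subgroups of finite index, choose a closed connected counterexample $M$ of least dimension. Then $M$ has no reduction. Let $\Gamma_i$ be the image of $G_i$ in the diffeomorphism group of $M$. Since $\Gamma_l$ is infinite, there is an $i$ with $\Gamma_{i-1}$ finite and $\Gamma_i$ infinite. We shall find a reduction.

\step{Connected factors}
If $G_i/G_{i-1}$ is a torus or a line, then $G_i^\circ$ acts nontrivially through a finite covering of this factor. The fixed set of a torus has Euler characteristic $\chi(M)$, so one of its components is a reduction. A line acts by the flow of a vector field $X\ne0$, which a subgroup of index at most $2$ in $G$ multiplies by positive constants. The time $\tau$ map $f$ has $\Lef f=\chi(M)$, and for small $\tau>0$ its fixed points are the zeros of $X$. An essential class of $\langle f\rangle$ is a union of classes of the flow, so one of these is essential. Apply Lemma \ref{average}, with $\RR^\times$ acting by scalars on the Lie algebra of $J^r$.

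\step{Discrete factors}
Let $\Delta$ be the centralizer of $\Gamma_{i-1}$ in $\Gamma_i$. It is infinite and normalized by $G$, and its commutator subgroup is finite and central. If $2|\Gamma_{i-1}|$ divides $m$, then $a\mapsto a^m$ is a homomorphism of $\Delta$ with abelian image. Its kernel is finite. For otherwise the kernel would contain arbitrarily large abelian groups of exponent dividing $m$, whereas the ranks of elementary abelian $p$-groups acting effectively on $M$ are bounded (Mann and Su \cite{MS}).

Suppose one of these kernels has order greater than $|\chi(M)|$. By (\ref{finite}) it contains $f\ne1$ with $\chi(\Fix f)=\Lef f\ne0$. The centralizer of $f$ has finite index in $G$, so a component of $\Fix f$ is a reduction.

We may therefore assume that the torsion subgroup of $\Delta$ is finite. For suitable $m$, the group $\Delta^m$ is then nontrivial and torsion free, and it embeds in $\Gamma_i/\Gamma_{i-1}$. So $\Delta^m\otimes\QQ$ contains a nonzero finite-dimensional invariant subspace with real eigenvalues. By the Lie--Kolchin theorem, after passing to a subgroup of finite index, $G$ is triangular on its complexification, with positive eigenvalues. Let $A$ be the intersection of $\Delta^m$ with a minimal invariant rational subspace of it. The commutator subgroup of $G$ is unipotent on $A\otimes\QQ$, and so by irreducibility it acts trivially. Hence $G$ spans a field of endomorphisms of $A\otimes\QQ$. Its action on $A\otimes\RR$ is thus given by a homomorphism $\mu$ into a positive diagonal group, and no $\mu(g)\ne1$ has the eigenvalue $1$.

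We write $A$ additively. Being torsion free of finite rank, it has only finitely many subgroups of each finite index. By Proposition \ref{abelian}, after passing to subgroups of finite index in $A$ and $G$, there is a finitely generated $B\subset A$ of full rank with an essential $r$-class and with $\Fix B=\Fix A=Z$. If $\mu$ is trivial, Lemma \ref{average} applies at once. So fix $\gamma=\mu(g)\ne1$.

The {\em weights} at $x\in Z$ are the characters $w\co A\to\CC^\times$ occurring in $T_xM\otimes\CC$. As $M$ is compact, the homomorphisms $\log|w|$ form a bounded $\gamma$-invariant subset of $\Hom(A,\RR)$. Hence all weights are unitary. We claim that {\em there is an essential class along which all weights are trivial on $mA$, for some $m>0$.}

If $A$ is finitely generated, take $B=A$. The $n$-tuples listing the weights along essential $r$-classes form a nonempty invariant definable subset of the torus $\Hom(A,S^1)^n$, and the claim follows from Lemma \ref{torus}.

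If $A$ is not finitely generated, we show that a single $m$ serves on all of $Z$. Since $\OO$ is Noetherian, we may enlarge $B$ so that at every $x\in Z$ the derivatives of $B$ and of $A$ have the same linear span. Then the compact $G$-space
\[\Omega=\{(x,w)\co x\in Z,\ w\text{ a weight at }x\}\]
maps injectively onto a definable subset of $Z\times\Hom(B,S^1)$. So it has finitely many components, and $H^1(\Omega;\ZZ)$ is free of finite rank. Each $a\in A$ gives a map $(x,w)\mapsto w(a)$ from $\Omega$ to the circle, and hence a class in $H^1(\Omega;\ZZ)$. This equivariant homomorphism cannot be injective, so by irreducibility it is zero.

Taking continuous arguments of the functions $w(a)$, we get an equivariant linear map from $A\otimes\RR$ to the space of continuous functions on $\Omega$ modulo locally constant ones. There $G$ acts by isometries, so the map kills every eigenvector of $\gamma$. Thus $w$ is constant on each component of $\Omega$, and there are only finitely many weights. They are all trivial on $(\gamma^j-1)A$ for some $j>0$. This subgroup contains some $mA$, because $\gamma^j-1$ satisfies an integral polynomial with nonzero constant term. The claim is proved.

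Enlarge $B$ so that it maps onto the finite group $A/mA$, and pass to the subgroup of $G$ acting trivially on that group. Let $\YY$ consist of those $\rho\in\Hom(B,J^r)$ that are unipotent on $B\cap mA$. By the Jordan decomposition, each has a unique expression
\[\rho(a)=\rho_s(a)\exp\nu(a),\]
where $\rho_s$ is a homomorphism on $A/mA$, and $\nu$ is a linear map on $A\otimes\RR$ whose values are nilpotent and commute with each other and with $\rho_s$. Both factors are polynomial in $\rho$, since $\nu(b)=m^{-1}\log\rho(mb)$. Hence $\nu\mapsto\nu\circ\tau^{-1}$ defines an algebraic action on $\YY$ of the diagonal matrices $\tau$, commuting with conjugation.

In both cases above, the jets of $mA$ are unipotent along $C_\rho$ for every $\rho\in\YY$. So the displayed formula gives the jets there of all elements of $A$. It follows that $gC_\rho=C_{\mu(g)\rho}$. By the claim, some $C_\rho$ with $\rho\in\YY$ is essential. Lemma \ref{average} now gives a reduction. This contradiction proves Theorem \ref{main}, subject to Proposition \ref{index}. \qed

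\section*{Proof of Proposition \ref{index}}

We may assume that $f$ is not the identity. Put $Z_0=\Fix f$, and let $X(p)$ be the orthogonal projection of $f(p)-p$ onto $T_pM$. We work in a definable open neighborhood of $Z_0$ in which $X$ vanishes exactly on $Z_0$. The index of $X$ there is $\pm\Lef f$. The plan is to stratify $Z_0$ by natural sets and to deform $X$, letting it depend on a frame and a covector, until it vanishes only near covectors conormal to the strata.

We begin with a lemma on groups. Fix $E=\RR^d\subset\RR^n$ and $l\ge1$. Let $H_0\subset J^l$ consist of the jets whose linear part preserves $E$, and put $K_0=O(E)\times O(E^\perp)$. Every $h\in H_0$ is uniquely $h'\omega$, where $\omega\in K_0$ and the linear part of $h'$ has positive definite symmetric diagonal blocks. The formula
\[h_t=((1-t)h'+t\,{\rm id})\,\omega\qquad(0\le t\le1)\]
deforms $H_0$ into $K_0$ and commutes with left and right multiplication by $K_0$. In particular $K_0$ is a maximal compact subgroup.

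\begin{lemma}\label{retract}
For every definable subgroup $H\subset H_0$ there is a continuous definable $H$-equivariant map of $H_0/K_0$ onto a single $H$-orbit in $H_0/K_0$. It can be chosen definably when $H$ varies in a definable family.
\end{lemma}
\begin{proof}
Take a faithful algebraic representation $V$ of $H_0$, and let $\PP$ be the space of inner products on $V$. There is an equivariant map $H_0/K_0\to\PP$. Conversely, an $H$-orbit in $\PP$ has compact stabilizers, so it maps equivariantly to $H_0/K_0$. It therefore suffices to map $\PP$ onto one of its $H$-orbits.

Choose a composition series $(V_i)$ for $H$, with factors $W_i$. Let $U_j$ be the group of all $u$ with $(u-1)V_i\subset V_{i-j}$ for every $i$, and put $\PP_j=\PP/U_j$. Then $\PP_1$ is the product of the spaces of inner products on the $W_i$, and $\PP_j=\PP$ for large $j$. We construct equivariant maps $r_j$ of $\PP$ onto orbits $Ho_j\subset\PP_j$.

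The image of $H$ in $\prod GL(W_i)$ has finite index in a completely reducible algebraic group. By Mostow's theorem \cite{Mo}, that group is self-adjoint for some $o_1\in\PP_1$. So $Ho_1$ is closed and totally geodesic. If $g\in\PP$ has image $\bar g\in\PP_1$, the function $q\mapsto\operatorname{tr}(q^{-1}\bar g+\bar g^{-1}q)$ is proper and strictly convex along geodesics. Let $r_1(g)$ be its unique minimum point on $Ho_1$.

Suppose $r_j$ is given. The fibres of $\PP_{j+1}\to\PP_j$ are affine spaces under $\bigoplus\Hom(W_i,W_{i-j})$, and their images in $\PP_1$ make them Euclidean. The stabilizer of $o_j$ acts on its fibre as a definable group of isometries. The translations in this group form a vector space, and the quotient by them is compact. So one of its orbits is an affine subspace; choose $o_{j+1}$ in it. Then $Ho_{j+1}$ meets each fibre over $Ho_j$ in an affine subspace.

An inner product $g$ splits the flag $(V_i)$. Every point of $\PP$ is then uniquely the image under some $u\in U_1$ of a block diagonal inner product. Requiring the $j$th block superdiagonal of $u$ to vanish selects a point in each fibre of $\PP_{j+1}\to\PP_j$. Take the point selected over $r_j(g)$, and let $r_{j+1}(g)$ be its orthogonal projection to $Ho_{j+1}$ within that fibre.

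These maps are continuous, definable and equivariant. They depend only on the flag and the points $o_j$, so definable choice gives the last assertion.
\end{proof}

\step{Charts and families}
Let $\varpi$ be the nearest point retraction onto $M$. An $l$-frame $c$ at $p$ has a unique representative $\hat c(u)=\varpi(p+q(u))$ with $q\co\RR^n\to T_pM$ polynomial of degree at most $l$. For small $u$ we write $c+u$ for the jet of $\hat c(u+\cdot)$, of whatever order is needed. If a chart has $l$-jet $c$, then its $k$-jet at $u$ differs from that of $\hat c$ by $O(|u|^{l+1-k})$. Here and below the constants are locally uniform in the frame. When a symmetry is involved, constants and limits are taken in $\FF$. We regard frame bundles as closed definable subsets of Euclidean spaces.

A {\em family} on a locally closed definable set $Y$ is a bounded definable map $(y,\eps)\mapsto s_\eps(y)\in\RR^n$, defined and continuous on the part $\eps>0$ of a neighborhood of $Y\times\{0\}$. Limits {\em at} $y_0$ are taken as $(y,\eps)\to(y_0,0)$. We use two facts.

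\begin{description}
\item[(L)] Let $Y_R$ be the compact set of $y\in Y$ with $|y|\le R$ and $\dist(y,\overline Y\setminus Y)\ge1/R$. There are positive rationals $\alpha,N$ such that, for small $\eps$, the map $s_\eps$ is defined and continuous on $Y_{\eps^{-\alpha}}$, and on this set $|y-y'|\le\eps^N$ implies $|s_\eps(y)-s_\eps(y')|\le\eps$.

\item[(G)] Let $Y\to\Sigma$ be continuous and definable. If a bounded definable map is a family on each fibre, then it is a family over the complement of a closed definable subset of $\Sigma$ of smaller dimension. The same holds for families tending to $0$ at every point.
\end{description}
Fact (L) follows from uniform continuity on compact sets and the power bound for definable functions. Fact (G) holds because, by generic triviality, taking the closure of a definable set commutes with passing to a generic fibre. Apply this to the graph, the set of discontinuities, and the complement of the domain.

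\step{The induction}
A pair $(c,\xi)\in P^k\times S^{n-1}$ represents the covector $\langle\xi,Dc^{-1}(\cdot)\rangle$. We construct a decreasing sequence of closed natural sets $Z\subset Z_0$. Each comes with a Whitney stratification of $Z_0\setminus Z$ by natural analytic manifolds; let $\Lambda$ be the closure of the union of their conormal bundles. Each also comes with a family $s$ on some $P^k\times S^{n-1}$, satisfying
\[s_\eps(c\omega,\omega^{-1}\xi)=\omega^{-1}s_\eps(c,\xi)\qquad(\omega\in O(n))\]
and the following conditions:
\begin{description}
\item[(A)] $|s|\to1$ at each point whose covector is outside $\Lambda\cup T^*M|_Z$;
\item[(B)] if $\phi$ is a symmetry at $x\in Z(\FF)$, then $s_\eps(\phi c,\xi)-s_\eps(c,\xi)\to0$ at every point over $x$;
\item[(C)] near each $(c,\xi,0)$ not over $Z_0$, we have $s_\eps=w/(|w|+\eps)$, where $w=Dc^{-1}X$.
\end{description}
We start with $Z=Z_0$, $k=1$, and the formula in (C). Condition (B) holds because $D\phi(X)-X\circ\phi=O(|X|^2)$.

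Given these data, put $d=\dim Z<n$. Let $\Sigma$ be the set of points near which $Z$ is an analytic $d$-manifold along which all the earlier strata satisfy Whitney's conditions. It is natural and open in $Z$, its complement in $Z$ has dimension less than $d$, and $\Lambda|_\Sigma$ is conormal to $\Sigma$. After shrinking $\Sigma$, we shall make it a stratum and replace $Z$ by $Z'=Z\setminus\Sigma$. If $d=0$ this requires no change in $s$, so assume $d>0$.

Replace $\eps$ by a high power of itself. Then the convergence in (A) becomes uniform on the set of points of $Y_{1/\eps}$ at distance at least $\eps^2$ from the excluded set, where $Y$ is the domain of $s$. Let $N$ be the exponent in (L) for this new $s$, and fix an integer $l\ge k+N$.

\step{Boundary values}
Let $Q$ be the principal $H_0$-bundle of $l$-frames over $\Sigma$ that take $E$ to $T\Sigma$. Put
\[\mathbb D=\{v\in E^\perp\co|v|\le2\},\qquad \mathbb A=\{v\in\mathbb D\co|v|\ge1\},\qquad \Xi=S^{n-1}\setminus E^\perp .\]
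Then
\[\sigma_\eps(c,v,\xi)=s_\eps(c+\eps v,\xi)\]
is a $K_0$-equivariant family on $Q\times\mathbb A\times\Xi$, and $|\sigma|\to1$ everywhere. For a symmetry $\phi$, the $k$-frames $(\phi c)+\eps v$ and $\phi(c+\eps v)$ differ by $O(\eps^{N+1})$. So (L) and (B) give
\begin{equation}\label{sym}
\sigma_\eps(\phi c,v,\xi)-\sigma_\eps(c,v,\xi)\to0
\end{equation}
at every point over the source of $\phi$.

For $c,c'\in Q$, write $c\sim c'$ if $\sigma_\eps(ch,v,\xi)-\sigma_\eps(c'h,v,\xi)\to0$ at every point of $H_0\times\mathbb A\times\Xi$. This is a definable equivalence relation, invariant under $H_0$. By (\ref{sym}) we have $\phi c\sim c$ over $\FF$. Call two points of $\Sigma$ equivalent if they carry equivalent frames. Choose definably a frame $m=m(x)\in Q$, depending only on the equivalence class of $x$, that is equivalent to some frame at $x$. Then $H=\{\eta\in H_0\co m\eta\sim m\}$ is a definable group.

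We claim that
\begin{equation}\label{unif}
\sigma_\eps(m\eta h,v,\xi)-\sigma_\eps(mh,v,\xi)\to0\quad\text{everywhere on }H\times H_0\times\mathbb A\times\Xi .
\end{equation}
By (G) this holds at all points over some $\eta_1\in H$. Near any other point of $H$, write $\eta=\eta_2\eta'$ with $\eta_2\in H$ fixed and $\eta'$ near $\eta_1$. The relation $m\eta_2\sim m$ allows us to remove $\eta_2$, and (\ref{unif}) follows.

Apply Lemma \ref{retract} to $H$. After moving $m$ in its fibre, which conjugates $H$, we may assume that the resulting map $r$ goes onto the orbit of the base point of $H_0/K_0$. Put $K=H\cap K_0$. For each $c\in Q$ over $x$ there is $h\in H_0$ with
\begin{equation}\label{model}
c\sim mh,\qquad r(hK_0)=K_0 .
\end{equation}
The coset $Kh$ is unique. It depends only on the equivalence class of $c$, it is continuous on the fibre $Q_x$, and it is equivariant under the right action of $K_0$.

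\step{Filling in}
For each $m$ we construct a family $\Phi^m$ of unit vectors on $H_0\times\mathbb D\times\Xi$, invariant under $K$ on the left and equivariant under $K_0$ on the right.

For $v\in\mathbb A$, let $\Phi^m_\eps(h,v,\xi)$ be the normalized center of the smallest ball containing $\{\sigma_\eps(m\kappa h,v,\xi)\co\kappa\in K\}$. By (\ref{unif}) its difference from $\sigma_\eps(mh,v,\xi)$ tends to $0$. Let $\xi_t$ be obtained from $\xi$ by multiplying its $E^\perp$-component by $1-t$ and normalizing. For $1/2\le|v|\le1$ put
\[\Phi^m_\eps(h,v,\xi)=\Phi^m_\eps(h_t,v/|v|,\xi_t),\qquad t=2-2|v|.\]
For $|v|\le1/2$ put $\Phi^m_\eps(h,v,\xi)=h_1^{-1}\Psi_\eps(2h_1v,h_1\xi_1)$. Here $\Psi_\eps$ must be a $K$-equivariant map from
\[\{(v,\xi)\in E^\perp\times E\co|v|\le1,\ |\xi|=1\}\subset\RR^n\]
to $S^{n-1}$, equal to $\Phi^m_\eps(1,v,\xi)$ when $|v|=1$.

We obtain $\Psi_\eps$ by normalizing
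\begin{equation}\label{generic}
|v|\,\Phi^m_\eps(1,v/|v|,\xi)+(1-|v|)\,q(v,\xi),
\end{equation}
where $q\co\RR^n\to\RR^n$ is a $K$-equivariant polynomial map. Such maps form a finitely generated module over the invariants. So those of some bounded degree take, at each point with isotropy group $L$, every value in the fixed space $(\RR^n)^L$. The vanishing of (\ref{generic}) at such a point therefore imposes $\dim(\RR^n)^L$ independent conditions on $q$. But the points of our domain with isotropy group $L$ form a set of dimension less than $\dim(\RR^n)^L$, because $|\xi|=1$. By equivariance we need consider only one $L$ from each of finitely many conjugacy classes. Hence (\ref{generic}) has no zero for generic $q$.

The group $K_0$ has only countably many conjugacy classes of closed subgroups, and a countable definable set is finite. So our groups $K$ lie in finitely many classes, and the bound on the degree can be taken independent of $m$. Choose $q$ definably in $(m,\eps)$. For fixed $m$ it is continuous in small $\eps>0$. This completes the construction of $\Phi^m$.

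Now set $\Phi_\eps(c,v,\xi)=\Phi^m_\eps(h,v,\xi)$, with $m$ and $h$ as in (\ref{model}). This map is definable and $K_0$-equivariant. It depends only on the equivalence class of $c$, so for every symmetry
\begin{equation}\label{exact}
\Phi_\eps(\phi c,v,\xi)=\Phi_\eps(c,v,\xi).
\end{equation}
On each fibre over $\Sigma$ it is a family, and by (\ref{unif}) we have $\Phi-\sigma\to0$ there for $v\in\mathbb A$. By (G), the points of $\Sigma$ over which either assertion fails for the total space form a set of dimension less than $d$. That set is natural, by (\ref{sym}) and (\ref{exact}). We delete its closure from $\Sigma$ and put $Z'=Z\setminus\Sigma$.

\step{The new family}
Let $\alpha',N'$ be the exponents in (L) for $\Phi$. Since $\Sigma$ is an analytic manifold open in $Z$, there is a rational $\beta$ with $0<\beta<\min(\alpha',1)$ and the following property. If $\eps$ is small, $x\in\Sigma$ and $\dist(x,Z')\ge\eps^{2\beta}$, then
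\begin{equation}\label{curv}
\begin{aligned}
\dist(y-x,T_x\Sigma)&\le\eps^{-1/2}|y-x|^2 &&(y\in Z),\\
\dist(T_y\Sigma,T_x\Sigma)&\le\eps^{-1/2}|y-x| &&(y\in\Sigma).
\end{aligned}
\end{equation}
Fix an integer $k'\ge2(l+N'+2)$. For a $k'$-frame $c$ at $p$, let $\delta(c)$ be the distance from $p$ to $Z'$, measured after the ambient inner product has been changed on $T_pM$ to make $Dc$ an isometry. If $Z'$ is empty, $\delta=\infty$.

Call $(c,\eps)$ {\em active} if $\delta(c)\ge\eps^\beta$ and $\hat c(u)\in Z$ for some $|u|\le2\eps$. Take such a $u$ of least norm. For $\eps$ small, locally uniformly in $c$, we have $\hat c(u)\in\Sigma$, and $u$ is normal to $\hat c^{-1}(\Sigma)$. By (\ref{curv}), every $u_1\in\hat c^{-1}(Z)$ near $0$ satisfies
\begin{equation}\label{near}
|u_1|^2\ge|u|^2+\tfrac12|u_1-u|^2 .
\end{equation}
So $u$ is unique and depends continuously on $c$. Choose $\omega\in O(n)$ such that the $l$-frame $c'=(c+u)\omega$ lies in $Q$. Put $v=-\omega^{-1}u/\eps\in\mathbb D$ and $\xi'=\omega^{-1}\xi$, and let $\xi'_E$ be the $E$-component of $\xi'$.

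Let $\psi$ be the continuous function that is $0$ below $1$, linear on $[1,2]$, and $1$ above $2$. Define
\begin{align*}
\theta&=\psi(\delta(c)/\eps^\beta)\;\psi(|\xi'_E|/\eps^\beta)\;(1-\psi(|v|)),\\
s'_\eps(c,\xi)&=(1-\theta)\,s_\eps(c,\xi)+\theta\,\omega\,\Phi_\eps(c',v,\xi').
\end{align*}
At inactive pairs put $\theta=0$ and $s'=s$. Since $\beta<\alpha'$, the point $(c',v,\xi')$ lies in the range covered by (L) whenever $\theta\ne0$ and $\eps$ is small. The formula does not depend on $\omega$, and $\theta$ vanishes on the boundary of the active set. Thus $s'$ is an $O(n)$-equivariant family on $P^{k'}\times S^{n-1}$. It clearly satisfies (C).

Condition (A) needs checking only at a point over $\Sigma$ whose covector is not conormal to $\Sigma$. Near such a point the first two factors of $\theta$ equal $1$. At inactive pairs the distance to $Z$ is at least a constant times $\eps$, so $|s'|=|s|\to1$. If $|v|\le1$, then $|s'|=1$. If $v\in\mathbb A$, the $k$-frames $(c'+\eps v)\omega^{-1}$ and $c$ differ by $O(\eps^{N+1})$. Hence $\omega\sigma_\eps(c',v,\xi')-s_\eps(c,\xi)\to0$. As $\Phi-\sigma\to0$, we again get $|s'|\to1$.

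For (B), let $\phi$ be a symmetry at $x\in Z'(\FF)$, and let $c$ tend to a frame at $x$. Denote the data belonging to $\phi c$ by tildes. Since $\phi$ preserves $Z'$, we have $\delta(\phi c)=(1+o(1))\,\delta(c)$. The charts $\widehat{\phi c}$ and $\phi\circ\hat c$ differ by $O(\eps^{k'+1})$ on the ball of radius $3\eps$. So if only one of the two pairs is active, its $\theta$ is $o(1)$.

If both pairs are active, then $|\tilde u|-|u|=O(\eps^{k'+1})$, and (\ref{near}) gives $\tilde u-u=O(\eps^{k'/2})$. By (\ref{curv}) we can choose $\tilde\omega$ so that
\[(\tilde\omega,\tilde c',\tilde v,\tilde\xi')=(\omega,\phi c',v,\xi')+O(\eps^{k'/2-1}).\]
It follows that $\tilde\theta-\theta\to0$. Where both $\theta$ and $\tilde\theta$ are nonzero, (L) and (\ref{exact}) show that the two values of $\Phi$ differ by at most $\eps$. Together with (B) for $s$, this proves (B) for $s'$ and completes the induction.

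\step{Conclusion}
The dimension of $Z$ drops at each step, so we reach $Z=\varnothing$. Then $\Lambda$ is the union of the conormal bundles of a Whitney stratification of $Z_0$ by natural sets.

Let $D$ be the unit disk bundle of $T^*M$ over a compact neighborhood of $Z_0$. Evaluate $s_\eps$ on the frames $u\mapsto\varpi(p+\iota u)$, where $\iota\co\RR^n\to T_pM$ is a linear isometry. By equivariance we get a vector $S_\eps(\zeta)\in T_pM$ for each unit covector $\zeta$ at $p$. On $D$ consider the section
\[\zeta\mapsto a\,S_\eps(\zeta/|\zeta|)+(1-a)X(p),\qquad a=\min(1,|\zeta|/\eps),\]
of the pullback of $TM$. By (A) and (C), for small $\eps$ its zeros lie in a prescribed regular neighborhood of $\Lambda\cap D$. It therefore pulls the Thom class back to a class in $H^n(D,D\setminus\Lambda)$, with coefficients in the orientation sheaf of $M$. Such a class is a conic Lagrangian cycle carried by $\Lambda$. Its intersection number with the zero section is, up to sign, the index of $X$.

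We now use Kashiwara's theorems \cite[Chapter IX]{KS}; see also \cite[Chapter 5]{Sc}. For a subanalytic Whitney stratification of a compact set, every Lagrangian cycle carried by $\Lambda$ is an integral combination of the characteristic cycles of the components $S$ of the strata. The characteristic cycle of $S$ meets the zero section with intersection number $\chi_c(S)$. Thus $\Lef f$ is an integral combination of the numbers $\chi_c(S)$. Since $\Lef f\ne0$, some stratum is essential. \qed

\section*{Proof of Theorem \ref{sharp}}

Theorem \ref{main} shows that (c) implies (a), and (a) implies (b) because $\chi(\RR P^2)=1$. Assume (b). Let $N$ be the closure of the commutator subgroup, and let $V$ be the space of continuous homomorphisms $N\to\CC$.

Suppose that $0\ne\ell\in V$ satisfies $\ell(gxg^{-1})=\lambda(g)\ell(x)$ for a character $\lambda$ of $G$. We claim that $\lambda$ has finite image in $\CC^\times/\RR^\times$. If not, choose $g_0$ with $\lambda(g_0)\ne1$ and put $b(g)=\ell(g_0gg_0^{-1}g^{-1})$. Then $b(gh)=b(g)+\lambda(g)b(h)$, so
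\[g\cdot z=\lambda(g)z+b(g)\]
is an affine action on $\CC$. It extends to $\RR P^2$. The orbits at infinity are infinite by the assumption on $\lambda$. The other orbits are infinite because $N$ acts by the translations $(\lambda(g_0)-1)\ell$. This contradicts (b).

Next we show that $V$ is finite-dimensional. Let $N=N_1\supset N_2\supset\cdots$ be the closed lower central series. Put $A=\pi_0(N/N_2)$ and $\Pi=\pi_0(G/N)$. In the exact sequence
\[\pi_1(G/N)\to A\to\pi_0(G/N_2)\to\Pi\to1\]
all groups other than $A$ are finitely generated, and $\Pi$ is abelian, hence finitely presented. So $A$ is a finitely generated $\ZZ[\Pi]$-module. If $A\otimes\CC$ had infinite dimension, its support in $\Hom(\Pi,\CC^\times)$ would have positive dimension. For some $g$, the function $\lambda\mapsto\lambda(g)$ would then take all but finitely many complex values on the support. By Nakayama's lemma each $\lambda$ in the support has an eigenvector in $V$, and this contradicts the claim. Thus $A$ has finite rank, and $\dim V<\infty$.

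Since $G$ acts on $V$ through an abelian group, the claim now gives a subgroup $G'\supset N$ of finite index with only real eigenvalues on $V$. Iterated commutators generate a dense subgroup of $B=N_i/N_{i+1}$. Hence the space of continuous homomorphisms $B\to\CC$ embeds equivariantly in $V^{\otimes i}$. Such homomorphisms extend from the open subgroup $B^\circ$ to $B$. It follows that $B/B^\circ$ has finite rank and real eigenvalues. It follows also that the quotient of $B^\circ$ by its maximal torus has real eigenvalues, and hence an invariant flag. Finally, $N$ is nilpotent and $G'/N$ is abelian. So $G'$ is real supersoluble. \qed

\begin{thebibliography}{99}\small

\bibitem{An} M. Andr\'e, Localisation de la lissit\'e formelle, {\em Manuscripta Math.} {\bf 13} (1974).

\bibitem{Bo} C. Bonatti, Champs de vecteurs analytiques commutants, en dimension 3 ou 4: existence de z\'eros communs, {\em Bol. Soc. Brasil. Mat.} {\bf 22} (1992).

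\bibitem{tD} T. tom Dieck, The Burnside ring of a compact Lie group I, {\em Math. Ann.} {\bf 215} (1975).

\bibitem{vdD} L. van den Dries, {\em Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, The elementary theory of restricted analytic fields with exponentiation, {\em Ann. of Math.} {\bf 140} (1994).

\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, {\em Duke Math. J.} {\bf 84} (1996).

\bibitem{Fr} J. Frisch, Points de platitude d'un morphisme d'espaces analytiques complexes, {\em Invent. Math.} {\bf 4} (1967).

\bibitem{Fu} F. B. Fuller, The existence of periodic points, {\em Ann. of Math.} {\bf 57} (1953).

\bibitem{Gh} \'E. Ghys, Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e, {\em Bol. Soc. Brasil. Mat.} {\bf 24} (1993).

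\bibitem{Gr} M. Gromov, Rigid transformations groups, in {\em G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Hermann, 1988.

\bibitem{GL} N. Guelman and I. Liousse, Actions of Baumslag--Solitar groups on surfaces, arXiv:1004.2126.

\bibitem{Hi14} M. W. Hirsch, Fixed points of local actions of nilpotent Lie groups on surfaces, arXiv:1405.2331.

\bibitem{Hi17} M. W. Hirsch, Zero sets of abelian Lie algebras of vector fields, {\em J. Lie Theory} {\bf 27} (2017).

\bibitem{HT} M. W. Hirsch and F.-J. Turiel, Zero sets of Lie algebras of analytic vector fields on real and complex 2-dimensional manifolds, II, arXiv:1606.08322.

\bibitem{HW} M. W. Hirsch and A. Weinstein, Fixed points of analytic actions of supersoluble Lie groups on compact surfaces, arXiv:math/0002013.

\bibitem{KS} M. Kashiwara and P. Schapira, {\em Sheaves on Manifolds}, Springer, 1990.

\bibitem{Li} E. Lima, Common singularities of commuting vector fields on 2-manifolds, {\em Comment. Math. Helv.} {\bf 39} (1964).

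\bibitem{MS} L. N. Mann and J. C. Su, Actions of elementary $p$-groups on manifolds, {\em Trans. Amer. Math. Soc.} {\bf 106} (1963).

\bibitem{Ma} H. Matsumura, {\em Commutative Algebra}, second edition, Benjamin/Cummings, 1980.

\bibitem{Mo} G. D. Mostow, Self-adjoint groups, {\em Ann. of Math.} {\bf 62} (1955).

\bibitem{PPS} Y. Peterzil, A. Pillay and S. Starchenko, Linear groups definable in o-minimal structures, {\em J. Algebra} {\bf 247} (2002).

\bibitem{Pl} J. Plante, Fixed points of Lie group actions on surfaces, {\em Ergodic Theory Dynam. Systems} {\bf 6} (1986).

\bibitem{Ra} M. S. Raghunathan, {\em Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Ri} J. Rib\'on, Fixed points of nilpotent actions on $S^2$, arXiv:1208.4510.

\bibitem{Sc} J. Sch\"urmann, {\em Topology of Singular Spaces and Constructible Sheaves}, Birkh\"auser, 2003.

\bibitem{Ta} M. Tamm, Subanalytic sets in the calculus of variation, {\em Acta Math.} {\bf 146} (1981).

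\bibitem{Te} M. Temkin, Functorial desingularization over $\QQ$: boundaries and the embedded case, {\em Israel J. Math.} {\bf 224} (2018); arXiv:0912.2570.

\bibitem{Tu} F.-J. Turiel, Analytic actions on compact surfaces and fixed points, {\em Manuscripta Math.} {\bf 110} (2003).

\bibitem{Ze} A. Zeghib, Subsystems of Anosov systems, {\em Amer. J. Math.} {\bf 117} (1995).

\end{thebibliography}

\end{document}
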